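\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,framed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{property}{Property}
\newtheorem{invariant}{Invariant}
\newcommand{\defi}{\operatorname{def}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\hd}{\widehat{\delta}}

\begin{document}
\title{Exact Generalized Matching in Subquadratic Time:\\
$b$-Matchings and Bidirected Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we give a truly subquadratic algorithm for the general matching problem of Edmonds and Johnson, which includes weighted $b$-matching, $f$-matching and $f$-edge cover with arbitrary edge multiplicities, and minimum cost bidirected flow. The algorithm is exact and deterministic. It takes $m^{5/3+o(1)}\log^{O(1)}U$ time on an instance with $m$ edges whose weights, demands, and capacities are integers of magnitude at most $U$. To our knowledge, every previous algorithm with polylogarithmic dependence on $U$ takes quadratic time on sparse graphs.

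The two technical contributions are an approximation scheme for $b$-matching whose \emph{additive} error does not depend on $b$, and a scaling method that converts such a scheme into an exact algorithm.
\end{abstract}

\section{Introduction}

Most of the tractable problems on degree constrained subgraphs are special cases of a single integer program, which Edmonds and Johnson~\cite{EJ70} called \emph{general matching}. It contains both minimum cost flow and weighted non-bipartite matching. On graphs with $m$ edges and polynomially bounded data, the first of these is solved in $m^{1+o(1)}$ time~\cite{CKL22,BCK23} and the second in $\tilde O(m^{3/2})$ time~\cite{GT91,DPS18}. Their common generalization has not benefited from either bound on sparse graphs, where it still takes quadratic time.

In this paper we break the quadratic barrier. The problems are defined as follows. Graphs have $n$ vertices and $m$ edges, and may contain loops and parallel edges. For $x:E\to\mathbb R$ we write $\deg_x(v)$ for the sum of $x$ over the edges at $v$, with loops counted twice.

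\begin{description}
\item[$b$-matching] A $b$-matching is a function $x:E\to\mathbb Z_{\ge0}$ with $\deg_x(v)\le b(v)$ for all $v$. It is \emph{perfect} if equality always holds. Its weight is $w(x)=\sum_e w(e)x(e)$.
\item[General matching] We are given an integer matrix $A$ with $m$ columns and no zero row, in which the absolute values in each column sum to at most $2$. The problem is to maximize $w(x)$ over integer vectors $x$ with $\beta^-\le Ax\le\beta^+$ and $l\le x\le u$, or to report that there are none.
\end{description}

All input numbers are integers of magnitude at most $U\ge2$. A column of $A$ is an edge of a bidirected graph, so the second problem is also known as \emph{minimum cost bidirected flow}. When $A$ is the incidence matrix of an undirected graph it specializes to $f$-matching, $f$-factor, and $f$-edge cover in a multigraph whose multiplicities are written in binary.

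\paragraph{Classic Reductions.}
Replacing each vertex $v$ by $b(v)$ clones turns a $b$-matching into an ordinary matching, but the new graph is not even of polynomial size. The efficient reduction is due to Anstee~\cite{Ans87}. One solves the fractional problem by minimum cost flow, rounds the solution, and restores the $O(n)$ lost units of degree one at a time by Edmonds' search. With Gabow's implementation of the search~\cite{Gab18} and an almost linear time flow algorithm, this takes $m^{1+o(1)}+O(n(m+n\log n))$ time for polynomially bounded data. The searches are the bottleneck.

Scaling algorithms avoid the analogous bottleneck in ordinary matching by finding augmenting paths in batches. Their analysis rests on the fact that many \emph{disjoint} paths cannot all be long. This extends to small capacities. Weighted $f$-factors can be found in $\tilde O(mn^{2/3})$ time in simple graphs~\cite{DHZ20} and in $\tilde O(m\sqrt{f(V)})$ time in multigraphs~\cite{Gab23}. With large capacities it fails, since $\Omega(n)$ augmenting walks may share a path of $\Omega(n)$ edges. There is a related obstacle for approximation. Huang and Pettie~\cite{HP17} obtain $(1\pm\epsilon)$-approximate $f$-matchings and $f$-edge covers in almost linear time through relaxed complementary slackness. That method incurs an error on every copy of every edge in the solution, and they observe that it does not fit the blossoms of $b$-matching. When $b$ is large, a $(1-\epsilon)$-approximation guarantees less than rounding the flow does.

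\paragraph{New Results.}
We write $\Oh(\cdot)$ to suppress factors $m^{o(1)}\log^{O(1)}U$.
\begin{itemize}
\item We solve general matching exactly, in deterministic $\Oh(m^{5/3})$ time (Theorem~\ref{thm:main}).
\item For $b$-matching with weights in $[0,1]$ we compute a dual solution with laminar support and additive error $\epsilon(m+n)$ in $\Oh(m\epsilon^{-2}+m^{3/2})$ time. In bounded degree graphs, which is the case we need, we compute a $b$-matching with the same error in $\Oh(m\epsilon^{-2})$ time (Theorem~\ref{thm:approx}). The error is independent of $b$.
\item We show that $O(\log(mU))$ calls to this scheme, with $\epsilon=\Theta(m^{-1/3})$, leave only $\Oh(m^{2/3})$ units of degree to be restored by Edmonds' search.
\item We give an almost linear time algorithm that finds disjoint odd sets accounting for an $\Omega(1/\log^2n)$ fraction of the \emph{total} violation of the blossom constraints (Lemma~\ref{lem:sep}).
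\end{itemize}

\paragraph{Comparison to Previous Results.}
Our bound is polynomially better than $mn$ when $m\le n^{3/2-\Omega(1)}$. It gives no improvement on denser graphs, and it does not reach the $\tilde O(m^{3/2})$ bound for ordinary weighted matching. The recent almost linear time algorithm for matchings and $f$-factors~\cite{OAI26} treats unweighted simple graphs, and we do not use it.

Several ingredients have precedents. It is classical that a $b$-matching is a $T$-join plus twice a fractional solution; see~\cite{ACEG83,Sch03}. Ahn and Guha~\cite{AG14} combine an iterative LP solver with odd cut computations to get a multiplicative approximation for $b$-matching. Padberg and Rao~\cite{PR82} find one most violated odd set with a Gomory--Hu tree. Liquidating the large blossoms and reoptimizing the small ones in each scale is the strategy of Duan, Pettie, and Su~\cite{DPS18}. As in the reduction of Huang and Pettie from $f$-edge cover to $f$-matching~\cite{HP17}, it is essential that the approximation algorithm also reports a nearly optimal dual.

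\paragraph{Structure of the Paper.}
Section~\ref{sec:basis} reviews the LP and the blossoms of $b$-matching. Section~\ref{sec:conn} reduces general matching to $b$-matching and relates the latter to $T$-joins. Section~\ref{sec:alg} presents the approximation scheme, the scaling algorithm, and the exact algorithm. Section~\ref{sec:sep} supplies the procedure that finds violated odd sets.

\section{Basis of $b$-Matching}\label{sec:basis}

\paragraph{Notation.}
For $S\subseteq V$, the sets $\delta(S)$ and $\gamma(S)$ consist of the edges with one end and with both ends in $S$. A function on vertices or edges is extended to sets by summation. A set $S$ is \emph{odd} if $b(S)$ is odd. A \emph{fractional} $b$-matching is a real $x\ge0$ with $\deg_x\le b$. The \emph{deficiency} of $v$ is $\defi(v)=b(v)-\deg_x(v)$, and $v$ is \emph{unsaturated} if this is positive. We say $x$ \emph{fills} $S$ if $x(\gamma(S))=\lfloor b(S)/2\rfloor$. Vertices with $b(v)=0$ are tacitly deleted. The maximum weight of a $b$-matching is denoted $\OPT$.

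All numbers below are rationals with a common denominator and $\log^{O(1)}(mU)$ bits. We use the following deterministic algorithms.
\begin{enumerate}[label=(F\arabic*),itemsep=0ex]
\item A minimum cost flow and optimal vertex potentials can be found in $\Oh(m)$ time~\cite{BCK23}. The potentials are residual distances, which a second flow computation provides.
\item For polynomially bounded integer capacities, a Gomory--Hu tree can be found in $m^{1+o(1)}$ time~\cite{AKL25}. This is a tree on $V$ in which deleting any edge $uv$ splits $V$ into the two sides of a minimum $u$--$v$ cut.
\item A maximum weight perfect matching, with optimal duals and their blossoms, can be found in $\Oh(m\sqrt n)$ time~\cite{GT91}.
\item One search of Edmonds' algorithm for ordinary weighted matching takes $O(m+n\log n)$ arithmetic operations~\cite{Gab18}.
\item A $(1-\epsilon)$-approximate maximum weight matching takes $O(m\epsilon^{-1}\log\epsilon^{-1})$ arithmetic operations~\cite{DP14}.
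\end{enumerate}

\subsection{LP Formulation}

A \emph{dual} is a pair $y:V\to\mathbb R$ and $z:2^V\to\mathbb R_{\ge0}$ such that the support $\Omega$ of $z$ is laminar. Define
\[
Z(X)=\sum_{S\supseteq X}z(S),\qquad yz(uv)=y(u)+y(v)+Z(\{u,v\}),
\]
\[
D_b(y,z)=\sum_v b(v)y(v)+\sum_S\left\lfloor \frac{b(S)}2\right\rfloor z(S).
\]
The dual is \emph{dominating} if $yz(e)\ge w(e)$ for all $e$, and \emph{nonnegative} if $y\ge0$. An edge is \emph{tight} if $yz(e)=w(e)$. For every $x$ we have the identity
\begin{equation}\label{eq:gap}
\begin{split}
D_b(y,z)-w(x)={}&\sum_e x(e)\bigl(yz(e)-w(e)\bigr)+\sum_v y(v)\defi(v)\\
&+\sum_S z(S)\bigl(\lfloor b(S)/2\rfloor-x(\gamma(S))\bigr).
\end{split}
\end{equation}
By Edmonds' theorem, $\OPT$ is the minimum of $D_b$ over nonnegative dominating duals~\cite{Edm65}, \cite[Ch.~31]{Sch03}. To \emph{liquidate} $S$ is to add $z(S)/2$ to $y(v)$ for all $v\in S$ and then set $z(S)=0$. This preserves domination and raises $D_b$ by at most $z(S)/2$.

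\subsection{Blossoms and Complementary Slackness}

In the rest of this section $G$ is loopless and has maximum degree $O(1)$.

\begin{property}[Structured Solution]\label{pro:struct}
A $b$-matching $x$ and a dual $(y,z)$ form a \emph{structured solution} if the following hold.
\begin{enumerate}[itemsep=0ex]
\item {\it Domination.} The dual is dominating.
\item {\it Tightness.} Each edge with $x(e)>0$ is tight.
\item {\it Maturity.} Each $S\in\Omega$ is odd, has at least two vertices, and is filled by $x$.
\item {\it Criticality.} For each $S\in\Omega$ and $v\in S$ there is a $b$-matching $x^{S,v}$ on the tight edges of $\gamma(S)$ that leaves $v$ unsaturated and fills all $B\in\Omega$ with $B\subseteq S$.
\end{enumerate}
The \emph{defect} of the solution is the total deficiency of the vertices with $y(v)>0$.
\end{property}

By \eqref{eq:gap}, if $y\ge0$ and the defect is zero then $w(x)=D_b(y,z)=\OPT$.

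\subsection{Augmenting Walks}

The next two lemmas are essentially known~\cite{Ans87,Gab18}. We prove them because we must start the search from solutions that Edmonds' algorithm did not produce.

\begin{lemma}\label{lem:search}
Let $(x,y,z)$ be a structured solution with $y\ge0$.
\begin{enumerate}[label=(\alph*),itemsep=0ex]
\item Given $S\in\Omega$ and $v\in S$, a $b$-matching $x^{S,v}$ can be found in $\Oh(|S|)$ time.
\item If the defect is positive, a structured solution with $y\ge0$ and smaller defect can be found in $\Oh(n)$ time. A saturated vertex becomes unsaturated only if its $y$-value is $0$.
\item In (b) the dual changes by a sequence of \emph{adjustments}. An adjustment by $\theta$ lowers the $y$-value of each unsaturated vertex with $y(v)>0$ by $\theta$, and changes no $y$-value by more than $\theta$. It changes $z$ only on maximal sets of $\Omega$, which may be new. For each maximal $S$ there is a $\sigma\in\{-1,0,1\}$ such that all $y$-values in $S$ change by $\sigma\theta$ and $z(S)$ changes by $-2\sigma\theta$.
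\end{enumerate}
\end{lemma}

\begin{proof}
Keep $\min\{x(e),2\}$ copies of each edge and $\min\{\defi(v),2\}$ units of each deficiency. Hide the rest, and lower $b$ accordingly to $b^-$. Let $H$ be the graph with $b^-(v)$ clones of each $v$, in which clones of adjacent vertices are adjacent. It has size $O(n)$, and the kept copies form a matching in it. Maturity says that $x(\delta(S))+\defi(S)=1$ for $S\in\Omega$. Hence no hidden copy leaves $S$ and no hidden deficiency lies in $S$, so $S$ is still odd and filled.

We check that $S$ is still critical. Let $x_S$ be the restriction of $x$ to $\gamma(S)$, and choose $x^{S,v}$ at minimum $\ell_1$ distance from $x_S$. The difference $x^{S,v}-x_S$ decomposes into closed alternating walks of even length and at most one open alternating walk. Suppose it contains an even closed alternating walk $C$, viewed as a signed vector. Then $x_S+C$ and $x^{S,v}-C$ are $b$-matchings on tight edges, and their sum is $x_S+x^{S,v}$. Both therefore fill all members of $\Omega$ inside $S$, contradicting the choice of $x^{S,v}$. So the difference is a single walk, which uses no edge twice in the same direction. Thus $x^{S,v}\ge x_S-2$, and $x^{S,v}$ contains all the hidden copies in $\gamma(S)$.

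Consequently, for each $S\in\Omega$, the tight subgraph of $H$ on the clones of $S$ is factor-critical once the children of $S$ are contracted. An unweighted Edmonds search from its unmatched node shrinks it to one nested blossom. We give the new inner blossoms $z$-value $0$. This builds an ordinary blossom structure in near linear time, and rematching inside it proves (a).

For (b), run one search (F4) in $H$, rooted at all free clones with positive $y$-value. It ends when it finds an augmenting path, or when an outer clone has $y$-value $0$, in which case we rematch to make that clone free. Either event lowers the defect. The dual adjustments of the search are as described in (c).

We claim that the clones of a vertex always have equal $y$-values and belong to the same blossoms of positive $z$-value. Suppose this holds before an adjustment by a positive amount. At that time no grow, shrink, expand, or augment step applies. In particular each nontrivial inner blossom has positive $z$-value. Let $v_1,v_2$ be clones of one vertex, and suppose $v_1$ is outer but $v_2$ is not. Then $v_2$ is in no blossom of positive $z$-value. It is not a root, so it has a mate $a$, and $v_1a$ is tight. Hence $a$ is either inner or in the outermost blossom of $v_1$. In the first case $v_2$ is outer. In the second $v_2$ is an inner singleton, and its parent has a tight edge to $v_1$, so a shrink step applies. Both cases are contradictory, so $v_2$ is outer whenever $v_1$ is. If $v_1$ lies in a nontrivial outer blossom, then $v_2$ has a tight edge into that blossom and must belong to it. If $v_1$ is an inner singleton, then $v_2$ is not outer and has a tight edge to the parent of $v_1$, so it is inner. The adjustment therefore preserves the claim.

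The new dual is thus a dual of $G$. An edge with hidden copies had two matched copies throughout the search, so it is tight and leaves no set of the new $\Omega$. A vertex with hidden deficiency had two free clones, so it lies in no such set. Restoring what was hidden therefore gives a structured solution.
\end{proof}

Repeated use of Lemma~\ref{lem:search} does not lengthen the numbers. Scale the data so that $w$, $y$, and $z$ are initially even integers. The roots are always adjusted together, and the ends of a tight edge have $y$-values of equal parity. Hence all labeled vertices have equal parity and each adjustment is an integer.

\begin{lemma}\label{lem:small}
A structured solution with $y\ge0$ and defect zero can be found in $\Oh(n^2)$ time.
\end{lemma}

\begin{proof}
Apply (F1) to the bipartite double cover of $G$ and symmetrize. This gives an optimal fractional $b$-matching $x$ and optimal vertex duals $y\ge0$. Then $(\lfloor x\rfloor,y,0)$ is structured and has defect $O(n)$. Apply Lemma~\ref{lem:search} until the defect is zero.
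\end{proof}

\section{Connection Between General Matchings, $b$-Matchings, and Joins}\label{sec:conn}

\subsection{From General Matching to $b$-Matching}

The following reduction is standard; cf.~\cite[Ch.~36]{Sch03}.

\begin{lemma}\label{lem:reduce}
General matching reduces in $\Oh(m)$ time to maximum weight perfect $b$-matching in a loopless graph with $O(m)$ vertices and maximum degree $4$. The new instance is feasible, and its numbers are integers bounded by $(mU)^{O(1)}$.
\end{lemma}

\begin{proof}
Variables with a zero column can be optimized separately. Adding slack variables and translating $x$, we may assume the constraints are $Ax=\beta$ and $0\le x\le u$. Add a row with a $1$ in each column of $\ell_1$ norm one, and add a column of weight $0$ with a $2$ in the new row. The right side of this row, and the capacity of this column, is an integer that is at least $\sum_eu(e)$ and has the parity of $\sum_v\beta(v)$. The new variable is integral in any solution. Now every column $e$ has exactly two \emph{ends}, each consisting of a row and a sign.

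Make each row $v$ a vertex of demand $\beta(v)$. For each column $e$ create two adjacent vertices of demand $u(e)$, one for each end. For a positive end in row $v$, join its vertex to $v$. For a negative end, join its vertex to $v$ through another new vertex of demand $u(e)$, and raise the demand of $v$ by $u(e)$. In a perfect $b$-matching the edges of this path carry $x(e)$ and $u(e)-x(e)$ alternately. We put weight $w(e)$ on one edge that carries $x(e)$. If some demand is negative, the instance is infeasible.

Next replace each vertex $v$ of degree $d>3$ by a path $v_1,a_1,v_2,\dots,a_{d-1},v_d$ of weight $0$, all of whose vertices have demand $b(v)$, and attach the $i$th edge of $v$ to $v_i$. This path can be saturated exactly when the $d$ edges carry $b(v)$ in total. Finally, take two copies of the graph and join each vertex to its copy by an edge of sufficiently negative weight. The result is feasible, and its optimum avoids these edges if and only if the original instance is feasible.
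\end{proof}

\subsection{From $b$-Matching to Joins}

Let $\hG=(V\cup\{r\},\hE)$ be obtained from $G$ by adding a vertex $r$ and an edge $vr$ of weight $0$ for each $v\in V$. Write $\hd(S)$ for the cut of $S\subseteq V$ in $\hG$. We extend a fractional $b$-matching to $\hE$ by $x(vr)=\defi(v)$, so that
\begin{equation}\label{eq:cut}
2x(\gamma(S))=b(S)-x(\hd(S)).
\end{equation}
The blossom constraint of an odd set $S$ now reads $x(\hd(S))\ge1$. It depends only on the \emph{truncation} $x^\circ=\min\{x,1\}$, which lies in the unit cube however large $b$ is. This is why our error will be independent of $b$.

A \emph{join} is a set $J\subseteq\hE$ whose degree at each $v\in V$ has the parity of $b(v)$. A join meets $\hd(S)$ for every odd $S$. For any $b$-matching $x$, the edges of $\hE$ with odd $x(e)$ form a join. For lengths $d\ge0$ let $\tau(d)$ be the minimum length of a join.

We need an optimal packing of odd cuts, which we take from a theorem of Seb\H{o}.

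\begin{theorem}[\cite{Seb90}]\label{thm:sebo}
Let $H$ be a connected bipartite graph with edge weights $\pm1$ and no negative cycle. Let $\pi(v)$ be the least weight of a path from $r$ to $v$. Then $|\pi(u)-\pi(v)|=1$ for each edge $uv$. Moreover, for each $i$, a component of the subgraph induced by $\{v:\pi(v)\le i\}$ is left by exactly one negative edge if it avoids $r$, and by none if it contains $r$.
\end{theorem}

\begin{lemma}\label{lem:pack}
Given $d:\hE\to\mathbb R_{\ge0}$, in $\Oh(|\hE|^{3/2})$ time we can find $\zeta\ge0$, supported on a laminar family of odd subsets of $V$, such that $\sum_S\zeta(S)=\tau(d)$ and $\sum_{S:\,e\in\hd(S)}\zeta(S)\le d(e)$ for all $e\in\hE$.
\end{lemma}

\begin{proof}
Contract the edges of length $0$, delete loops, and scale the lengths to even integers. Imagine each edge $e$ subdivided into $d(e)$ edges, with weight $-1$ along a minimum join and $+1$ elsewhere. Theorem~\ref{thm:sebo} applies. The components that avoid $r$, taken over all $i$, are odd and laminar. Their cuts are disjoint, and there is one for each negative edge. Their traces on $V$, with multiplicity, give $\zeta$.

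A subdivision vertex has zero or two negative edges, so it is not a local minimum of $\pi$. Hence an original edge $uv$ connects its ends from level $(\pi(u)+\pi(v)+d(uv))/2$ on. Given $\pi$ on the original vertices, Kruskal's algorithm therefore lists all traces and their multiplicities.

It remains to compute $\pi(v)=\tau_v-\tau(d)$, where $\tau_v$ is the minimum length of a join when the parity of $b(v)$ is reversed. Give $r$ the parity of $b(V)$. Using edges of length $0$ and new even vertices, split the vertices so that all degrees are at most $3$. Replace each vertex by a clique of length $0$ that has one node for each incident edge and one or two spare nodes, so that its size has the parity of the vertex. Perfect matchings correspond to joins, and deleting a spare node reverses a parity. Find a minimum length perfect matching by (F3), attach a new free node to a spare node of $r$, and run one search (F4) from it. When a spare node of $v$ becomes outer, rematching the path to it would give a perfect matching of all other nodes that satisfies complementary slackness. So $\tau_v$ can be read off the dual objective at that moment. Every spare node of a vertex $v\ne r$ does become outer, because $\hG$ is connected and thus $\tau_v$ is finite.
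\end{proof}

\section{Approximation and Exact Algorithms for $b$-Matching}\label{sec:alg}

We first give the approximation scheme for bounded weights. We then use it inside a scaling algorithm, and finish with a small number of Edmonds searches.

\subsection{Approximation for Small Weights}

\begin{theorem}\label{thm:approx}
Let $G$ have weights in $[0,1]$, let $N\ge|V|+|E|$, and let $4/N\le\epsilon\le1$.
\begin{enumerate}[label=(\alph*),itemsep=0ex]
\item In $\Oh(N\epsilon^{-2}+N^{3/2})$ time we can find a nonnegative dominating dual such that $D_b(y,z)\le\OPT+\epsilon N$ and $Z(\{v\})\le4$ for all $v$.
\item Suppose $G$ is loopless and each vertex has degree $O(1)$ or $b(v)=1$. In $\Oh(N\epsilon^{-2})$ time we can find a $b$-matching of weight at least $\OPT-\epsilon N$.
\end{enumerate}
\end{theorem}

We measure the violation of all blossom constraints by a single number.

\begin{definition}
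A function $p:V\to\mathbb R_{\ge0}$ \emph{repairs} $\xi:\hE\to\mathbb R_{\ge0}$ if $\xi(\hd(S))+p(S)\ge1$ for every odd $S\subseteq V$.
\end{definition}

\begin{lemma}\label{lem:penalty}
If the weights are in $[0,1]$ and $p$ repairs a fractional $b$-matching $x$, then $w(x)-p(V)\le\OPT$.
\end{lemma}

\begin{proof}
Take an optimal nonnegative dominating dual that minimizes $\sum_Sz(S)$. If some $S\in\Omega$ had $Z(S)>1$, we could lower $z(S)$ and keep domination. By laminarity, $Z(\{v\})\le1$ for all $v$. By \eqref{eq:cut}, every set $S$ has $x(\gamma(S))\le\lfloor b(S)/2\rfloor+p(S)/2$. Now \eqref{eq:gap} gives $\OPT-w(x)\ge-\sum_Sz(S)p(S)/2\ge-p(V)/2$.
\end{proof}

The following lemma is proved in Section~\ref{sec:sep}.

\begin{lemma}\label{lem:sep}
There is an integer $K=O(\log^2N)$ with the following property. Given $\xi\in[0,1]^{\hE}$ with a common denominator $N^{O(1)}$, in $N^{1+o(1)}$ time we can find a family $\mathcal S$ of disjoint odd sets such that $\xi$ is repaired by some $p$ with
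\[
p(V)\le1+K\sum_{S\in\mathcal S}\bigl(1-\xi(\hd(S))\bigr).
\]
\end{lemma}

The algorithm keeps the degree constraints and the blossom constraints apart. A flow $x$ obeys the former, and a vector $\xi\in[0,1]^{\hE}$ is pushed toward the latter. A bonus $\ell(e)$ on the first unit of each edge persuades $x^\circ$ to cover $\xi$. For $\ell:\hE\to\mathbb R_{\ge0}$ define the convex function
\[
\Phi(\ell)=\max\{w(x)+\ell\cdot x^\circ : x\text{ is a fractional $b$-matching}\}.
\]
To evaluate it, replace each $e\in\hE$ by an uncapacitated copy of weight $w(e)$ and a unit capacity copy of weight $w(e)+\ell(e)$. The degree of each $v\in V$ must be $b(v)$, and that of $r$ is free. This is a flow problem in the bipartite double cover, so (F1) yields a maximizer and an optimal LP dual in $\Oh(N)$ time. The dual is a vector $y^0$ whose slacks $s(uv)=y^0(u)+y^0(v)-w(uv)$ and $s(vr)=y^0(v)$ are nonnegative and satisfy
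\begin{equation}\label{eq:phi}
\Phi(\ell)=\sum_vb(v)y^0(v)+\sum_{e\in\hE}\max\{0,\ell(e)-s(e)\}.
\end{equation}
The support of an optimal $b$-matching in $\hE$ contains a join, so
\begin{equation}\label{eq:upper}
\OPT\le\Phi(\ell)-\tau(\ell).
\end{equation}

The algorithm appears in Figure~\ref{fig:approx}. Its step size $\eta=\Theta(\epsilon/K^2)$ is a power of two, and it runs for $T=\Theta(K^2/\epsilon^2)$ iterations, which take $\Oh(N\epsilon^{-2})$ time in total. A bar denotes an average over the iterations.

\begin{figure}[ht]
\begin{framed}
Set $\ell_1=\xi_1=0$. For $t=1,\dots,T$:
\begin{enumerate}[itemsep=0ex]
\item {\it Flow.} Find a maximizer $x_t$ for $\Phi(\ell_t)$.
\item {\it Odd Sets.} Apply Lemma~\ref{lem:sep} to $\xi_t$, obtaining $\mathcal S_t$. Define the affine function $a_t(\xi)=K\sum_{S\in\mathcal S_t}(1-\xi(\hd(S)))$.
\item {\it Adjustment.} Set
\[
\ell_{t+1}=\ell_t-\eta\,(x_t^\circ-\xi_t),\qquad \xi_{t+1}=\xi_t-\eta\,(\ell_t+\nabla a_t).
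\]
Clip $\ell_{t+1}$ to $[0,2]$ and $\xi_{t+1}$ to $[0,1]$, and round both down to multiples of $\eta^2$.
\end{enumerate}
Return $\bar x$ and $\bar\ell$.
\end{framed}
\caption{The approximation algorithm for weights in $[0,1]$.}\label{fig:approx}
\end{figure}

\begin{lemma}\label{lem:game}
The vector $(\bar x)^\circ$ is repaired by some $p$ with
$\Phi(\bar\ell)-\tau(\bar\ell)\le w(\bar x)-p(V)+\epsilon N/2$.
\end{lemma}

\begin{proof}
Each coordinate of $\ell$ and $\xi$ performs online gradient descent~\cite{Zin03}. Since the sets of $\mathcal S_t$ are disjoint, an edge is in at most two of their cuts, so every gradient has magnitude at most $2K+2$. If a coordinate has values $\alpha_t$ and gradients $g_t$, then for each $\alpha$ in its range
\[
(\alpha_{t+1}-\alpha)^2\le(\alpha_t-\alpha)^2-2\eta g_t(\alpha_t-\alpha)+O(\eta^2K^2).
\]
Summing over $t$, the average of $g_t(\alpha_t-\alpha)$ is $O(1/(\eta T)+\eta K^2)$. We choose the constants in $\eta$ and $T$ to make this at most $\epsilon/8$. We bound the quantity
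\[
Q=\frac1T\sum_t\Bigl(w(x_t)+\ell_t\cdot(x_t^\circ-\xi_t)-a_t(\xi_t)\Bigr)
\]
in two ways.

First compare $\xi_t$ with the indicator vector of a join $J$ of length $\tau(\bar\ell)$. A join meets every odd cut, so $a_t(J)\le0$. By the choice of $x_t$ and the convexity of $\Phi$,
\[
Q\ge\Phi(\bar\ell)-\tau(\bar\ell)-\epsilon N/8.
\]
Next let $q=\max\{0,\bar\xi-\frac1T\sum_tx_t^\circ\}$, and compare $\ell_t$ with the vector that is $2$ where $q>0$ and $0$ elsewhere. By Lemma~\ref{lem:sep}, $\xi_t$ is repaired by some $p_t$ with $p_t(V)\le1+a_t(\xi_t)$. Hence
\[
Q\le w(\bar x)-2q(\hE)-\bar p(V)+1+\epsilon N/8.
\]
Let $p(v)$ be $\bar p(v)$ plus the sum of $q$ over the edges at $v$, so that $p(V)\le\bar p(V)+2q(\hE)$. Truncation is concave, so $(\bar x)^\circ\ge\bar\xi-q$. Since $\bar p$ repairs $\bar\xi$, it follows that $p$ repairs $(\bar x)^\circ$. The two bounds on $Q$ and $1\le\epsilon N/4$ prove the lemma.
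\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
(a) Let $y^0$ and $s$ satisfy \eqref{eq:phi} for $\bar\ell$. Put $d=\min\{s,\bar\ell\}$, and let $\zeta$ be given by Lemma~\ref{lem:pack}. Return
\[
z=2\zeta,\qquad y(v)=y^0(v)-\sum_{S\ni v}\zeta(S).
\]
The constraint on the edge $vr$ gives $\sum_{S\ni v}\zeta(S)\le\min\{y^0(v),2\}$. Thus $y\ge0$ and $Z(\{v\})\le4$. For $e\in E$ we have $yz(e)-w(e)=s(e)-\sum_{S:\,e\in\hd(S)}\zeta(S)\ge0$, so the dual is dominating. Since $\tau(\bar\ell)\le\tau(d)+\sum_e(\bar\ell(e)-d(e))$, equation \eqref{eq:phi} gives
\[
D_b(y,z)=\sum_vb(v)y^0(v)-\tau(d)\le\Phi(\bar\ell)-\tau(\bar\ell).
\]
By Lemmas~\ref{lem:game} and~\ref{lem:penalty}, this is at most $\OPT+\epsilon N/2$.

(b) For $e\in\hE$ let $h(e)$ be the largest even integer not exceeding $\max\{0,\bar x(e)-1\}$. Let $b^-(v)$ be $b(v)$ minus the sum of $h$ over the edges of $\hE$ at $v$. Then $b^-$ has the same odd sets as $b$, and $\bar x-h$ is a fractional $b^-$-matching with $(\bar x)^\circ\le\bar x-h<3$. So the function $p$ of Lemma~\ref{lem:game} repairs it. By Lemma~\ref{lem:penalty}, some $b^-$-matching has weight at least $w(\bar x)-w(h)-p(V)$.

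The assumption on $G$ implies $b^-=O(1)$. The clone graph for $b^-$ therefore has size $O(N)$, and (F5) finds a $b^-$-matching within $\epsilon N/2$ of optimal in $\Oh(N/\epsilon)$ time. Adding $h$ gives a $b$-matching of weight at least $w(\bar x)-p(V)-\epsilon N/2$. By Lemma~\ref{lem:game} and \eqref{eq:upper}, this is at least $\OPT-\epsilon N$.
\end{proof}

\subsection{A Scaling Algorithm for General Weights}

From now on $G$ is the graph produced by Lemma~\ref{lem:reduce}. It has $n=O(m)$ vertices, demands $b_0$, and integer weights of magnitude at most $W$. Put
\[
N=4n,\qquad \epsilon=n^{-1/3},\qquad k=\epsilon N=4n^{2/3}.
\]
Call a set \emph{small} if it has at most $n^{1/3}$ vertices, and \emph{large} otherwise. Each scale halves a bound on the duality gap, at the price of giving up $O(k)$ units of demand.

\begin{invariant}[Approximate Complementary Slackness]\label{inv}
At scale $\Delta$ we hold demands $b\le b_0$ and a dual $(y,z)$, with $y$ of arbitrary sign, satisfying the following.
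\begin{enumerate}[itemsep=0ex]
\item {\it Domination.} The dual is dominating.
\item {\it Small Blossoms.} Every set in $\Omega$ is small.
\item {\it Gap.} There is a perfect $b$-matching $x$ with $D_b(y,z)-w(x)\le10k\Delta$.
\end{enumerate}
\end{invariant}

Initially $b=b_0$, $y=W$, $z=0$, and $\Delta$ is the least power of two exceeding $Wb_0(V)$. The invariant holds because the instance is feasible. A scale does not need to know $x$, but it produces one explicitly for the next scale. Figure~\ref{fig:scale} gives the steps. The idea is that sufficiently deep blossoms cannot dissolve during one scale, and that contracting them leaves only weights $O(\Delta)$.

\begin{figure}[ht]
\begin{framed}
\begin{enumerate}[itemsep=1ex]
\item {\it Local Optimization.} For each maximal $P\in\Omega$, apply Lemma~\ref{lem:small} to $G[P]$ with weights $w(uv)-y(u)-y(v)$, obtaining $(x_P,y_P,z_P)$. Add $y_P$ to $y$, and replace $z$ on the subsets of $P$ by $z_P$.

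\item {\it Contraction.} Define $w'(uv)=w(uv)-y(u)-y(v)+\Delta$. A \emph{core} is a maximal $S\in\Omega$ with $Z(S)>\Delta$. Form graphs $G_1$ and $G_2$ from $(G,w')$ by contracting each core and deleting the edges inside it. In $G_1$ the new vertex has demand $1$. In $G_2$ it has demand $b(S)$ and a loop of weight $2\Delta$.

\item {\it Approximation.} Discard the edges of negative weight. Using Theorem~\ref{thm:approx} with weights divided by $2\Delta$, find a primal solution $x_1$ of $G_1$ and a dual $(y_2,z_2)$ of $G_2$, each within $2k\Delta$ of optimal.

\item {\it Expansion.} Obtain $x'$ from $x_1$ by adding $x^{S,v}$ for each core $S$, where $v$ is the end of the edge of $x_1$ at $S$, or any vertex of $S$ if there is no such edge.

\emph{Lift} $(y_2,z_2)$ to a dual $(y',z')$ of $G$ as follows. Each vertex takes the $y_2$-value of its image, and each set is replaced by its preimage. Then, for each core $S$, add $Z(S)-\Delta$ to $z'(S)$, and set $z'(B)=z(B)$ for all $B\subsetneq S$.

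\item {\it Liquidation.} Set $b\leftarrow\deg_{x'}$, $y\leftarrow y+y'-\Delta/2$, and $z\leftarrow z'$. Liquidate all large sets.
\end{enumerate}
\end{framed}
\caption{One scale, taking Invariant~\ref{inv} from $\Delta$ to $\Delta/2$.}\label{fig:scale}
\end{figure}

\begin{lemma}\label{lem:local}
Local Optimization takes $\Oh(n^{4/3})$ time and preserves Invariant~\ref{inv}, with the same $x$. Afterward $(\sum_Px_P,y,z)$ is a structured solution.
\end{lemma}

\begin{proof}
The sets $P$ are small and disjoint, so $\sum_P|P|^2\le n^{4/3}$. On $G[P]$ the old values of $z$, with vertex duals $0$, form a nonnegative dominating dual for the reduced weights. The dual $(y_P,z_P)$ is an optimal one, so $D_b$ does not increase. An edge inside some $P$ is dominated by construction. Any other edge was dominated by $y$ alone, and $y$ has not decreased. The remaining parts of Property~\ref{pro:struct} are inherited from the solutions on the sets $P$.
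\end{proof}

In the next two lemmas $y$, $z$, and $Z$ have their values after Local Optimization. Replacing $y$ by the constant $\Delta/2$ gives a structured solution for $w'$. In particular
\begin{equation}\label{eq:wprime}
w'(uv)\le\Delta+Z(\{u,v\}).
\end{equation}
An edge that is not inside a core has $Z(\{u,v\})\le\Delta$, so all weights in $G_1$ and $G_2$ are at most $2\Delta$. Both graphs have at most $N$ vertices and edges in total, and $G_1$ meets the condition of Theorem~\ref{thm:approx}(b). The Approximation step is therefore valid. Discarded edges are dominated by any nonnegative dual. Let $\OPT'$ be the maximum $w'$-weight of a $b$-matching of $G$, not necessarily perfect.

\begin{lemma}\label{lem:core}
The vector $x'$ is a $b$-matching with $w'(x')\ge\OPT'-2k\Delta$. The dual $(y',z')$ is nonnegative, dominates $w'$, and has $D_b(y',z')\le\OPT'+2k\Delta$.
\end{lemma}

\begin{proof}
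For the sake of analysis, start from the structured solution for $w'$ and apply Lemma~\ref{lem:search} until the defect is zero. Call the resulting optimal solution $(x^*,y^*,z^*)$. All $y$-values start at $\Delta/2$. Until the adjustments total $\Delta/2$ no $y$-value is $0$, so no vertex becomes unsaturated. If they reach that total, all unsaturated vertices have $y$-value $0$ and the process stops. So the adjustments total at most $\Delta/2$.

Consider a core $S$. While $S$ is in $\Omega$, its current $Z$-value is at least $Z(S)-\Delta>0$. Its own $z$-value starts at no less than $Z(S)-\Delta$, by the maximality of cores. That value changes only while $S$ is maximal in $\Omega$, when it equals the current $Z$-value. Thus $S$ never leaves $\Omega$, and Lemma~\ref{lem:search}(c) gives the following.
\begin{enumerate}[label=(\roman*),itemsep=0ex]
\item $z^*(S)\ge Z(S)-\Delta>0$, and $z^*(B)=z(B)$ for all $B\subsetneq S$.
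\item $y^*$ has a constant value $y^*_S$ on $S$, and $2y^*_S+Z^*(S)=\Delta+Z(S)$.
\end{enumerate}
In particular, the same edges of $\gamma(S)$ are tight at the beginning and at the end.

Any $b$-matching on these tight edges that fills all members of $\Omega$ inside $S$, including $S$, has $w'$-weight
\[
c(S)=(\Delta+Z(S))\lfloor b(S)/2\rfloor+\sum_{B\subsetneq S}z(B)\lfloor b(B)/2\rfloor.
\]
This applies to each $x^{S,v}$ and to the restriction of $x^*$ to $\gamma(S)$. Let $c_1$ be the sum of $c(S)$ over the cores. Since $x^*$ fills each core, its remaining edges are feasible in $G_1$, and so $\OPT(G_1)+c_1\ge\OPT'$. The vector $x'$ is a $b$-matching by construction, and $w'(x')=w'(x_1)+c_1$. This proves the first claim.

Lifting raises the dual objective by an amount $c_2$ that does not depend on the dual being lifted. By (i), (ii), and laminarity, $(y^*,z^*)$ is the lift of a nonnegative dual of $G_2$. That dual is dominating, since it gives the loop at $S$ the value $2y^*_S+Z^*(S)-(Z(S)-\Delta)=2\Delta$ and agrees with $(y^*,z^*)$ on all other edges. Hence $\OPT(G_2)+c_2\le\OPT'$, which gives the bound on $D_b(y',z')$.

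Finally, $(y',z')$ dominates the edges outside the cores because $(y_2,z_2)$ does. An edge $uv$ inside a core $S$ receives at least $2\Delta$ from the constraint on the loop, and a further $Z(\{u,v\})-\Delta$ from the values added by lifting. This suffices by \eqref{eq:wprime}.
\end{proof}

\begin{lemma}\label{lem:scale}
A scale takes $\Oh(n^{5/3})$ time, lowers $b(V)$ by at most $24k$, and establishes Invariant~\ref{inv} for $\Delta/2$, with $x'$ in the role of $x$.
\end{lemma}

\begin{proof}
The time is dominated by the Approximation step, which takes $\Oh(N\epsilon^{-2}+N^{3/2})=\Oh(n^{5/3})$.

Let $D=D_b(\Delta/2,z)$. Passing from $w$ and $y$ to $w'$ and $\Delta/2$ changes no slack. So by \eqref{eq:gap}, the perfect $b$-matching $x$ of the invariant has $w'(x)\ge D-10k\Delta$. Lemma~\ref{lem:core} then gives $w'(x')\ge D-12k\Delta$. By \eqref{eq:gap} again, $D-w'(x')$ is at least $\Delta/2$ times the total deficiency of $x'$. That deficiency is therefore at most $24k$.

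Let $b'=\deg_{x'}\le b$. Since $(y',z')$ is nonnegative,
\[
D_{b'}(y',z')-w'(x')\le D_b(y',z')-w'(x')\le4k\Delta.
\]
The dual $(y+y'-\Delta/2,z')$ has the same slacks for $w$ as $(y',z')$ has for $w'$. So it dominates $w$, and its gap to the perfect $b'$-matching $x'$ is also at most $4k\Delta$.

The cores are small, so each large set is the preimage of a set of $z_2$. By Theorem~\ref{thm:approx}(a), the large sets containing any one vertex have total $z$-value at most $8\Delta$. Summing over the vertices, all large sets together have $z$-value at most $8\Delta n/n^{1/3}=2k\Delta$. Liquidating them raises the gap to at most $5k\Delta=10k(\Delta/2)$.
\end{proof}

\subsection{An $\Oh(m^{5/3})$ Algorithm}

\begin{theorem}\label{thm:main}
General matching can be solved exactly by a deterministic algorithm in $m^{5/3+o(1)}\log^{O(1)}U$ time.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:reduce}, and run scales until $\Gamma=10k\Delta$ is less than $1/b_0(V)$. There are $O(\log(mU))$ scales. Each lengthens the numbers by $O(\log(mU))$ bits, so they always have $\log^{O(1)}(mU)$ bits. We now hold a perfect $b$-matching $x$ with gap at most $\Gamma$, where $b_0(V)-b(V)=O(k\log(mU))$. Run Local Optimization once more, so that all sets in $\Omega$ are odd and critical.

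By \eqref{eq:gap} and the integrality of $x$, each edge with $x(e)>0$ has slack at most $\Gamma$, and the sets that $x$ does not fill have total $z$-value at most $\Gamma$. Set their $z$-values to $0$. Define weights $\widetilde w$ so that each edge with $x(e)>0$ is now tight and every other edge has the slack it had before. Then $|\widetilde w(e)-w(e)|\le\Gamma$ for all $e$. Edges that were tight are still tight, so the remaining sets are still critical. Thus $(x,y,z)$ is a structured solution for $\widetilde w$.

We restore the lost demand on new vertices, so as not to disturb the blossoms. For each $v$ with $b(v)<b_0(v)$, add a vertex $v^+$ of demand $b_0(v)-b(v)$. For each edge $uv$ of the original graph add those of $u^+v$, $uv^+$, and $u^+v^+$ whose ends exist, with weight $w(uv)$. The new graph has maximum degree $8$ and the same clone graph as $(G,b_0)$. Add $2L$ to every weight and $L$ to every $y$-value, where $L$ is large enough that $y\ge0$ and that every maximum weight solution is perfect. Give each $v^+$ a $y$-value large enough for domination.

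This is a structured solution of defect $O(k\log(mU))$. Lemma~\ref{lem:search} makes it optimal in $\Oh(kn)=\Oh(n^{5/3})$ time. Identifying $v^+$ with $v$ gives a perfect $b_0$-matching. Every perfect $b_0$-matching has $b_0(V)/2$ edges, counted with multiplicity, and each weight was perturbed by at most $\Gamma$. So ours is within $\Gamma b_0(V)<1$ of optimal for $w$. As $w$ is integral, it is optimal.
\end{proof}

\begin{corollary}
Maximum weight capacitated $b$-matchings and minimum cost integral bidirected flows can be computed in $\Oh(m^{5/3})$ time. The same holds for optimal weighted $f$-matchings, $f$-factors, and $f$-edge covers in a multigraph with $m$ distinct edges and multiplicities at most $U$.
\end{corollary}

\section{An Almost Linear Time Odd Set Algorithm}\label{sec:sep}

In this section we prove Lemma~\ref{lem:sep}. A Gomory--Hu tree exposes a most violated odd set~\cite{PR82}, but one tree is not enough for our purpose. Its violated cuts may form a single chain even when many disjoint violated sets exist. We therefore build the repair $p$ gradually. A small increment on many vertices eliminates the long chains, after which the tree must reveal many disjoint sets.

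\paragraph{Overview of the algorithm.}
Here $n=|V|$. We maintain $p$, initially $0$, and regard $p(v)$ as extra capacity on the edge $vr$. The \emph{value} of $S\subseteq V$ is $\xi(\hd(S))+p(S)$. The algorithm runs in stages $\rho=1/2,1/4,\dots$, ending with the first $\rho\le1/n$. At the start of stage $\rho$ every odd set has value at least $1-2\rho$. An odd set is \emph{bad} if its value is less than $1-\rho$, and the goal of the stage is to eliminate the bad sets.

Two vertices of $\hG$ are in the same \emph{class} if no cut of value less than $1-\rho$ separates them. A class is \emph{odd} if it is an odd set that avoids $r$. We keep one \emph{representative} in each odd class. As $p$ grows, classes only merge, and a merged odd class contains an earlier odd class. So within a stage we can always choose the new representatives among the old ones. A bad set is a union of classes, so it contains a representative.

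\paragraph{The steps of a stage.}
A stage consists of steps $j=2^{\lceil\log n\rceil},\dots,4,2,1$. Step $j$ does the following.
\begin{enumerate}[itemsep=0ex]
\item Compute a Gomory--Hu tree of $\hG$ by (F2), root it at $r$, and contract its edges of value at least $1-\rho$. The nodes of the resulting tree are the classes. Update the representatives.
\item Record the family $\mathcal S$ of inclusionwise maximal odd sets among the vertex sets of the subtrees rooted at nonroot nodes. These sets are disjoint and bad.
\item Add $\rho/j$ to $p(v)$ for each representative $v$.
\end{enumerate}

\begin{invariant}\label{inv:sep}
At the start of step $j$, every bad set contains fewer than $2j$ representatives.
\end{invariant}

\begin{lemma}\label{lem:step}
Invariant~\ref{inv:sep} holds, and no bad set remains after step $1$. A step that records $\mathcal S$ raises $p(V)$ by at most $2\sum_{S\in\mathcal S}(1-\xi(\hd(S)))$.
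\end{lemma}

\begin{proof}
The invariant is trivial for the first step. In step $j$, an odd set with at least $j$ representatives gains at least $\rho$ in value, so it is not bad afterward. This gives the invariant for the next step. After step $1$ a bad set would have no representative, so there is none.

Consider an odd class $C$ that lies in no member of $\mathcal S$. Neither the subtree at $C$ nor the subtree at any nonroot ancestor of $C$ is odd. Since $C$ is odd, the subtree at some child of $C$ is odd, and it belongs to $\mathcal S$. So there are at most $|\mathcal S|$ such classes. By the invariant, each member of $\mathcal S$ contains at most $2j-1$ representatives. There are thus at most $2j|\mathcal S|$ representatives in all, and $p(V)$ rises by at most $2\rho|\mathcal S|$. Each $S\in\mathcal S$ is bad, so $1-\xi(\hd(S))>\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
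After the last stage every odd set has value at least $1-1/n$. Adding $1/n$ to each $p(v)$ repairs $\xi$. Return the recorded family that maximizes $\sum_{S\in\mathcal S}(1-\xi(\hd(S)))$. By Lemma~\ref{lem:step}, we may take $K$ to be twice the total number of steps, which is $O(\log^2N)$. All capacities have a common denominator $N^{O(1)}$, so each step takes $N^{1+o(1)}$ time.
\end{proof}

\section{Conclusion}

We have shown that general matching, with arbitrary weights, demands, and capacities, can be solved in $\Oh(m^{5/3})$ time. The exponent comes from balancing $\Oh(\epsilon^{-2})$ flow and cut computations against $\Oh(\epsilon m)$ Edmonds searches.

It remains open whether general matching is as easy as ordinary weighted matching. If the factor $\epsilon^{-2}$ in Theorem~\ref{thm:approx} could be lowered to $\epsilon^{-1}$, the same scaling algorithm would run in $\Oh(m^{3/2})$ time, taking $\epsilon=n^{-1/2}$ and calling a set small if it has at most $\sqrt n$ vertices.

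\end{document}
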